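\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cons}[thm]{Construction}
\newtheorem*{convs}{Conventions}
\newtheorem*{org}{Organization}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cp}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title{Instanton Floer homology, broken fibrations, and basic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Donaldson basic class $K$ of a closed $4$-manifold of simple type, with $b_1=0$ and $b_2^+>1$, satisfies $K^2=2\chi+3\sigma$. This identity was predicted by Kronheimer and Mrowka and is implied by Witten's conjecture. Our proof uses instantons only. We find a relation in the instanton Floer homology of a surface times a circle that is governed by the Seiberg--Witten period, and we carry it along the fibers of a broken Lefschetz fibration. The error terms are controlled by the first two cohomology groups of mapping class groups.
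\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Instanton Floer homology shares many formal properties with monopole and Heegaard Floer homology, and Kronheimer and Mrowka proposed a precise comparison in \cite[Conjecture 7.24]{KM2}. One difficulty in any comparison is that spin$^c$ structures play no part in the definition of the instanton theory. Li and Ye \cite{LY} built a substitute for torsion spin$^c$ structures on Dehn surgeries. They closed their paper by asking how it interacts with the splitting of cobordism maps along basic classes, due to Baldwin and Sivek \cite{BS1}.

In Seiberg--Witten theory, a spin$^c$ structure $\mathfrak s$ on a $4$-manifold does more than label a summand. It also fixes the degree of that summand, through the number
$$d(\mathfrak s)=\tfrac14\big(c_1(\mathfrak s)^2-2\chi-3\sigma\big).$$
This number is the index of an operator that does not occur in instanton theory. So why should the basic classes of instanton theory know about it? The oldest form of the question concerns closed manifolds. It arose when Kronheimer and Mrowka \cite{KM1} introduced basic classes, and a positive answer is part of Witten's conjecture \cite{W}.

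\begin{conj}\label{conj:main}
The Donaldson basic classes of a $4$-manifold of simple type satisfy $K^2=2\chi+3\sigma$.
\end{conj}

We prove it in the setting of the structure theorem of \cite{KM1}, which is recalled in Subsection \ref{sub:series}.

\begin{thm}\label{thm:main}
Suppose $X$ is a closed $4$-manifold of Donaldson simple type, with $b_1(X)=0$ and $b_2^+(X)>1$ odd. Then every basic class $K$ of $X$ satisfies
$$K^2=2\chi(X)+3\sigma(X).$$
\end{thm}

\begin{cor}
Suppose further that $X$ is simply connected. Then every Donaldson basic class of $X$ is the first Chern class of an almost complex structure.
\end{cor}

\begin{proof}
Basic classes are integral lifts of $w_2(X)$ by \cite{KM1}. By the theorem of Wu and Hirzebruch--Hopf, such a lift comes from an almost complex structure exactly when its square is $2\chi+3\sigma$.
\end{proof}

Earlier results on Conjecture \ref{conj:main} come either from computing the Donaldson series, as in \cite{KM1,FS1}, or from a comparison with Seiberg--Witten invariants. G\"ottsche, Nakajima, and Yoshioka \cite{GNY} proved Witten's formula for projective surfaces, using work of Mochizuki. Feehan and Leness \cite{FL2} derived it for manifolds of Seiberg--Witten simple type from their $SO(3)$-monopole cobordism formula. As published in \cite{FL1}, that formula rests on a hypothesis about local gluing maps. We know of no earlier unconditional proof of Theorem \ref{thm:main}.

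\begin{rem}
We do not identify the Donaldson basic classes with the Seiberg--Witten basic classes, and we do not construct an isomorphism between Floer homologies.
\end{rem}

The proof has three parts. Let $\U=-\frac14p_1$ be the characteristic class of the universal adjoint bundle, so that $\mu(z)=\U/z$. Let $V_g$ be the instanton Floer homology of $\Sigma_g\times S^1$ for a bundle that is odd on $\Sigma_g$. Near $u=2$, define a function $a(u)$ by $a(2)=0$ and
\begin{equation}\label{eq:period}
a'(u)=\frac1\pi\int_0^{2\pi}\frac{d\theta}{\sqrt{16-(8-4u)\cos^2\theta}}.
\end{equation}
Note that $a'(2)=\frac12$ and $a''(2)=-\frac1{32}$. Up to a constant factor, $a$ is the period of Seiberg and Witten \cite{SW} that vanishes at the monopole point.

\begin{thm}\label{thm:period}
Suppose $r$ is a positive integer. On the generalized $2r$-eigenspace of $\mu(\Sigma_g)$ in $V_g$, we have $a(\U)/[\Sigma_g]=r$.
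\end{thm}

Thus $a(\U)$ behaves on surfaces like the first Chern class of a line bundle. We want to evaluate it on the whole $4$-manifold by moving the surface in a two-parameter family. A relation that holds on one surface need not hold in families, and the first obstruction lies in the cohomology of the mapping class group $\Gamma_g$ of $\Sigma_g$ relative to a disk. The second part of the proof removes this obstruction.

\begin{thm}\label{thm:first}
Suppose $g\ge3$ and $P$ is a polynomial in the classes $\kappa_j=\U^j/[\Sigma_g]$ that vanishes in $V_g$. Then the first obstruction $o(P)\in H^1(\Gamma_g;V_g)$ (\textit{c.f.} Definition \ref{defn:obstruction}) is zero.
\end{thm}

The third part shows that the next obstruction depends only on $\chi$ and $\sigma$. This gives the following identity, where $\lambda_K^w$ denotes the coefficient of $K$ in the Donaldson series.

\begin{prop}\label{prop:fibered}
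Suppose $X$ is as in Theorem \ref{thm:main} and $h\in H_2(X)$ has $h^2=n>0$. In $\widetilde X=X\#n\cp$, let $\Sigma=h-E_1-\dots-E_n$ and let $w$ be dual to $E_1$. Then for every integer $r>0$, we have
$$\sum_{K\cdot\Sigma=2r}\lambda_K^w\,\big(K^2-2\chi(\widetilde X)-3\sigma(\widetilde X)\big)=0,$$
where $K$ runs over basic classes of $\widetilde X$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $h$ with $h^2>0$ so that the numbers $K\cdot h$ are distinct for distinct basic classes of $X$. Let
$$\phi(t)=\sum_K\lambda_K\,\big(K^2-2\chi(X)-3\sigma(X)\big)e^{tK\cdot h}.$$
The quantity $K^2-2\chi-3\sigma$ is unchanged when we blow up and replace $K$ by $K\pm E$. So by the blow-up formula, the sum in Proposition \ref{prop:fibered} is, up to sign, the coefficient of $e^{2rt}$ in $\phi(t)\sinh t\,\cosh^{n-1}t$. The set of basic classes is symmetric under $K\mapsto-K$. Hence if $\phi\ne0$, its top exponent is nonnegative, and the top exponent of the product is positive. It is also even, since $\Sigma^2=0$. This contradicts Proposition \ref{prop:fibered}. Thus $\phi=0$, which is the assertion.
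\end{proof}

Several ideas below come from other sources. Applying a function of the Coulomb branch to the universal class is a standard device in physics; see Moore and Witten \cite{MW}, and Losev, Nekrasov, and Shatashvili \cite{LNS}. Theorem \ref{thm:period} is extracted from Mu\~noz's presentation of $V_g$ \cite{Mu}, by a generating function of the kind Zagier \cite{Za} used for the classical ring. Donaldson invariants of families go back to Ruberman \cite{Ru}. Perutz \cite{Pe} used broken fibrations to model Seiberg--Witten invariants, and the group $H^1(\Gamma_g;\Lambda^3H)$ was studied by Morita \cite{Mo}.

\begin{convs}
Manifolds are smooth, oriented, and connected. Floer homology has coefficients in $\C$. We identify classes with their Poincar\'e duals, and basic classes are taken modulo torsion. We write $u=\mu(\mathrm{pt})$. The surface $\Sigma_g$ has genus $g$ and contains a fixed disk $D$ with center $p$.
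\end{convs}

\begin{org}
Section \ref{sec:prelim} collects the background on the Donaldson series, on $V_g$, and on families. Section \ref{sec:mcg} proves Theorems \ref{thm:period} and \ref{thm:first} and computes the Floer homology near singular fibers. Section \ref{sec:blf} proves Proposition \ref{prop:fibered}. Section \ref{sec:future} lists some open problems.
\end{org}

\section{Instanton Floer homology and Donaldson invariants}\label{sec:prelim}

\subsection{The Donaldson series}\label{sub:series}

Suppose $X$ is closed, with $b_1=0$ and $b_2^+>1$ odd, and let $D_X^w$ be its Donaldson invariant. Then $X$ has \textbf{simple type} if $D_X^w((u^2-4)z)=0$ for all $w$ and $z$.

\begin{thm}[\cite{KM1,FS1}]
Suppose $X$ has simple type. There are finitely many characteristic classes $K$, called \textbf{basic classes}, and nonzero rational numbers $\lambda_K$, such that
$$D_X^w\big((1+\tfrac u2)e^{\mu(h)}\big)=e^{h^2/2}\sum_K\lambda_K^we^{K\cdot h},\qquad \lambda_K^w=(-1)^{(w^2+K\cdot w)/2}\lambda_K.$$
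Moreover, $-K$ is basic whenever $K$ is.
\end{thm}

The invariant $D_X^w$ is supported in one degree modulo $8$. Hence there is a constant $C$ such that, for every polynomial $q$,
\begin{equation}\label{eq:structure}
D_X^w\big(q(u)e^{\mu(h)}\big)=\tfrac12q(2)\,e^{h^2/2}\sum_K\lambda_K^we^{K\cdot h}+C\,q(-2)\,e^{-h^2/2}\sum_K\lambda_K^we^{iK\cdot h}.
\end{equation}

Blowing up preserves simple type. It multiplies $\sum\lambda_K^we^K$ by $\cosh E$, or by $\pm\sinh E$ if $E$ is added to $w$ \cite{FS2}. The elliptic surface $E(m)$ with $m\ge2$ has simple type, and $\sum\lambda_Ke^K=\pm\sinh^{m-2}T$, where $T$ is the fiber class \cite{KM1,FS1}.

\subsection{Relative invariants}

\begin{defn}
A \textbf{piece} is a compact $4$-manifold $N$ with a line bundle $w$, such that $\partial N$ is connected and $w$ is odd on some closed surface in $\partial N$.
\end{defn}

Let $C(N)$ be the instanton Floer complex of $(\partial N,w)$, and let $I(N)$ be its homology. We orient generators by determinant lines over $N$, and we reduce the grading modulo $2$ so that the relative invariant $1\in I(N)$ is even. With these conventions no homology orientation has to be chosen. An embedding of pieces induces an even map that sends $z\cdot1$ to $z\cdot1$, for every polynomial $z$ in $\mu$-classes.

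We use two standard facts.
\begin{enumerate}
\item For a framed knot $J\subset Y$, there is an exact triangle $I(Y)\to I(Y_m(J))\to I(Y_{m+1}(J))\to I(Y)$. In one of the three manifolds, which we may choose, the core of the filling is added to $w$. The map between the other two is the ordinary $2$-handle map \cite{Sc}, \cite[Section 2]{BS2}.
\item The map of a cobordism surgered along a loop $c$ is a nonzero multiple of the original map with $\mu(c)$ inserted, when $w$ is pulled back from the complement of $c$ \cite[Chapter 7]{Do}, \cite{DLVW}. In particular, a $2$-handle cobordism along $c$ followed by its reverse induces a nonzero multiple of $\mu(c)$.
\end{enumerate}

We also insert classes that involve diagonals. For a rational cycle $\mathbf z$ in $N^k$, the \textbf{insertion} along $\mathbf z$ is $(\U\times\dots\times\U)/\mathbf z$. Up to the normalizing factor, it is computed by counting pairs $(A,(x_1,\dots,x_k))$ such that $A$ is an instanton, $(x_j)\in\mathbf z$, and each $x_j$ lies in the degeneracy locus of its own pair of sections of the complexified adjoint bundle. The count depends only on $[\mathbf z]$; the compactness needed for this is checked in Proposition \ref{prop:families}.

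By the K\"unneth formula, every insertion is a polynomial in $\mu$-classes. If $N=X$ is closed, a factor $\U/[X]$ multiplies the count by the instanton number $\mathbf k$. For a cycle $S$ in $N$, the class $\U^j/[S]$ is the insertion along the diagonal image of $S$ in $N^j$.

\subsection{A surface times a disk}

Let $N_g=\Sigma_g\times D^2$, with $w$ dual to $\{p\}\times D^2$, so that $V_g=I(N_g)$. Let $H=H_1(\Sigma_g;\C)$, and write $\psi_c=\mu(c)$ for $c\in H$. Let $\omega_g\in\Lambda^2H$ be the symplectic element, and let $\Lambda_0^kH$ be the primitive part of $\Lambda^kH$. Put
$$\alpha=2\mu(\Sigma_g),\qquad\beta=-4u,\qquad\gamma=-2\sum_{i=1}^g\psi_i\psi_{i+g},$$
where $\psi_1,\dots,\psi_{2g}$ come from a symplectic basis. The K\"unneth formula gives, for a polynomial $q$,
\begin{equation}\label{eq:kunneth}
q(\U)/[\Sigma_g]=\tfrac12q'(u)\,\alpha+\tfrac12q''(u)\,\gamma.
\end{equation}

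The degree four involution splits $V_g$ as $V_g^+\oplus V_g^-$.

\begin{thm}[{Mu\~noz \cite{Mu}; see also \cite[Section 3]{CS}}]\label{thm:munoz}
Define $\zeta_0=1$, $\zeta_k=0$ for $k<0$, and
\begin{equation}\label{eq:recursion}
\zeta_{k+1}=\alpha\zeta_k+k^2(\beta+(-1)^k8)\zeta_{k-1}+2k(k-1)\gamma\zeta_{k-2}.
\end{equation}
Let $J_k=(\zeta_k,\zeta_{k+1},\zeta_{k+2})$. Then $V_g^+$ is generated from its unit by the $\mu$-classes, and
$$V_g^+=\bigoplus_{k=0}^g\Lambda_0^kH\otimes\C[\alpha,\beta,\gamma]/J_{g-k}.$$
We have $\gamma J_k\subset J_{k+1}\subset J_k$, and the monomials in $\alpha,\beta,\gamma$ with exponent sum less than $k$ form a basis of $\C[\alpha,\beta,\gamma]/J_k$. The eigenvalues of $(\alpha,\beta)$ on this quotient are $(4j,-8)$ for odd $j$ and $(4ij,8)$ for even $j$, with $|j|<k$.
\end{thm}

Multiplying degree $m$ by $e^{2\pi im/8}$ exchanges $V_g^+$ and $V_g^-$. So $V_g^-$ has the same description, with $8$ replaced by $-8$ in (\ref{eq:recursion}) and the parities of $j$ exchanged. The two spectra are disjoint, and hence $1$ generates all of $V_g$. In particular $\Gamma_g$ acts on $V_g$ through $Sp(2g,\Z)$. The monomial basis also shows that
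\begin{equation}\label{eq:colon}
\gamma q\in J_{k+1}\quad\Longleftrightarrow\quad q\in J_k.
\end{equation}

Adding a small handle to $\Sigma_{g-1}\times\{0\}$ gives an embedding $N_g\subset N_{g-1}$. The induced map $\pi:V_g\to V_{g-1}$ sets the two $\psi$-classes of the handle equal to zero.

\subsection{Families}

\begin{defn}
Suppose $B$ is a simplicial complex, covered by subcomplexes $B_i$ indexed by a partially ordered set, so that each point has a smallest index. A \textbf{system of pieces} over $B$ consists of a bundle of pieces over each $B_i$, and compatible fiberwise embeddings over $B_i\cap B_j$ for $i<j$.

Let $N_b$ be the smallest piece over $b\in B$. A \textbf{family of surfaces} is a family of $2$-cycles $S_b\subset N_b$. Ours will be the fibers of a smooth map, with at most isolated singular points in each fiber.
\end{defn}

We subdivide $B$ and order the vertices so that the pieces increase along each simplex $(v_0,\dots,v_m)$. The groups $I(N_b)$ and the maps between them form a coefficient system $\mathcal H$ on $B$, whose cochains on such a simplex take values in $I(N_{v_m})$. We allow a piece to carry a fixed insertion, disjoint from the smaller pieces embedded in it. That insertion is then included in the maps.

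\begin{prop}\label{prop:families}
Suppose $\dim B\le3$, and we are given a system of pieces and a family of surfaces over $B$.
\begin{enumerate}
\item There is a $\Z/2$-graded complex $\mathcal C(B)$, filtered by the dimension of simplices, whose spectral sequence has $E_2=H^*(B;\mathcal H)$.
\item Every polynomial $P$ in the classes $\kappa_j=\U^j/[S_b]$ determines an even class $n(P)\in H(\mathcal C(B))$, natural under pullback. Its component at a vertex $v$ is $P\cdot1\in I(N_v)$.
\item Suppose $\dim B\le2$ and the system is embedded in a constant family $N\times B$. Then there is a filtered chain map $\mathcal C(B)\to C^*(B;C(N))$ which induces the inclusion maps on coefficients. The image of $n(P)$, evaluated on a cycle in $B$, is the invariant of $N$ with the insertion swept out by $P$ over that cycle.
\item Term (3) holds for a closed $4$-manifold $N$, with $C(N)=\C$, provided the family of metrics used has no reducible solutions.
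\end{enumerate}
\end{prop}

\begin{proof}
This is the usual construction with families of broken metrics. We follow \cite[Section 3]{KM3} for perturbations, gluing, and signs; see \cite{Ye} for a systematic treatment of the higher homotopies.

Over a simplex $\tau=(v_0,\dots,v_m)$, trivialize the bundles and add collars, so that $N_{v_0}\subset\dots\subset N_{v_m}$. Stretching the intermediate boundaries gives an $(m-1)$-cube of metrics on $N_{v_m}\setminus N_{v_0}$. We choose these cubes by induction on $m$, so that they agree on faces. Counting isolated instantons gives maps $f_\tau:C(N_{v_0})\to C(N_{v_m})$. Let $\mathcal C(B)=\prod_\tau C(N_{v_m})$, with
$$(dc)_\tau=\partial c_\tau+\sum_{j<m}\pm c_{\partial_j\tau}+\sum_{j<m}\pm f_{(v_j,\dots,v_m)}\,c_{(v_0,\dots,v_j)}.$$
The ends of the one-dimensional moduli spaces give $d^2=0$. This proves (1).

For (2), use the $m$-cube of metrics on $N_{v_m}$ obtained by stretching $\partial N_{v_0},\dots,\partial N_{v_{m-1}}$. Map this cube to $\tau$ with degree one, so that the face where the $j$-th neck breaks goes to $(v_0,\dots,v_j)$ and the opposite face goes to $\partial_j\tau$. At a parameter lying over $b$, insert $P$ along $S_b$. The counts define a cochain $n$, and the ends of the one-dimensional cut-down spaces give $dn=0$.

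We must check that these spaces do not bubble, since the inserted points now move. The universal adjoint bundle extends over the Uhlenbeck compactification, away from the locus where the evaluation point is a bubble point. We choose the sections on this extension, continuous overall and generic on each stratum. On a broken face they are pulled back from the factor that contains the evaluation point. We also put the inserted chains in general position with respect to all diagonals.

A bubble lowers the dimension of the background moduli space by $8$, and its position restores $4$. A condition at $x_j$, which has codimension $4$, is lost only if $x_j$ equals a bubble point, and that incidence also has codimension $4$. So each bubble lowers the dimension of the cut-down space by at least $4$. Cut-down spaces of dimension at most one therefore miss the lower strata. The same count proves that insertions depend only on homology classes.

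Independence of choices follows by working over $B\times[0,1]$, and naturality follows by working over a mapping cylinder. For (3) and (4), apply the construction to $B\times[0,1]$, with the given system over $B\times\{0\}$ and constant data on $N$ over $B\times\{1\}$.
\end{proof}

\begin{defn}\label{defn:obstruction}
Suppose $P\cdot1=0$ at every vertex. Then $n(P)$ lies in the first step of the filtration. Its leading term $o(P)\in H^1(B;\mathcal H^{\rm odd})$ is the \textbf{first obstruction} of $P$.
\end{defn}

The components of ${\rm Diff}(\Sigma_g,D)$ are contractible, by Earle and Schatz. Theorem \ref{thm:first} refers to the universal bundle with fiber $N_g$ over the $3$-skeleton of $B\Gamma_g$, with $S_b=\Sigma_g\times\{0\}$.

\section{Instanton Floer homology and mapping class groups}\label{sec:mcg}

\subsection{The period relation}

\begin{proof}[Proof of Theorem \ref{thm:period}]
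On this eigenspace $u-2$ is nilpotent, so $a(\U)/[\Sigma_g]$ is defined by (\ref{eq:kunneth}). Suppose first that $r$ is odd. We work in the local factor $\mathcal O$ of $\C[\alpha,\beta,\gamma]/J_g$ at $(4r,-8,0)$. Put $\beta_\pm=\beta\pm8$. Then $\beta_+=8-4u$ is nilpotent and $\beta_-$ is a unit.

Since $\zeta_k\in J_g$ for $k\ge g$, the series $\sum\zeta_kt^k/k!$ is a polynomial over $\mathcal O$. Let $F_0$ and $F_1$ be its even and odd parts. The recursion (\ref{eq:recursion}) is equivalent to
\begin{align*}
(1-\beta_-t^2)F_0'-\beta_-tF_0&=(\alpha+2\gamma t^2)F_1,\\
(1-\beta_+t^2)F_1'-\beta_+tF_1&=(\alpha+2\gamma t^2)F_0.
\end{align*}
Hence $F=\sqrt{1-\beta_-t^2}\,F_0+\sqrt{1-\beta_+t^2}\,F_1$ satisfies $F(0)=1$ and
$$F'=\frac{\alpha+2\gamma t^2}{\sqrt{(1-\beta_-t^2)(1-\beta_+t^2)}}\,F.$$

Substitute $t=\beta_-^{-1/2}\sin\theta$. The first square root becomes $\cos\theta$, and the second is a polynomial in $t$ because $\beta_+$ is nilpotent. So $F$ becomes a trigonometric polynomial in $\theta$. With $\Delta=16-\beta_+\cos^2\theta$, the equation reads
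$$\frac{dF}{d\theta}=\pm i\,\frac{\alpha+2\gamma\beta_-^{-1}\sin^2\theta}{\sqrt\Delta}\,F.$$
Write $\langle\cdot\rangle$ for the average over $\theta\in[0,2\pi]$. In a local Artinian $\C$-algebra, $e^{2\pi ix}=1$ forces $x\in\Z$. So the periodicity of $F$ gives
\begin{equation}\label{eq:integral}
\alpha\,\langle\Delta^{-1/2}\rangle+2\gamma\beta_-^{-1}\langle\sin^2\theta\,\Delta^{-1/2}\rangle\in\Z.
\end{equation}
Reducing modulo the maximal ideal shows that this integer is $r$.

By (\ref{eq:period}), we have $a'=2\langle\Delta^{-1/2}\rangle$ and $a''=-4\langle\cos^2\theta\,\Delta^{-3/2}\rangle$. We also have
$$\frac d{d\theta}\big(\sin\theta\cos\theta\,\Delta^{-1/2}\big)=-\sin^2\theta\,\Delta^{-1/2}-\beta_-\cos^2\theta\,\Delta^{-3/2}.$$
Averaging this identity shows that the left side of (\ref{eq:integral}) equals $\frac12a'\alpha+\frac12a''\gamma$. By (\ref{eq:kunneth}), this is $a(\U)/[\Sigma_g]$.

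If $r$ is even, we work in $V_g^-$. This exchanges $\beta_+$ and $\beta_-$ in the two differential equations and in the definition of $F$. The equation for $F$ is unchanged.
\end{proof}

\subsection{The first obstruction}

\begin{proof}[Proof of Theorem \ref{thm:first}]
We treat $V_g^+$ and $V_g^-$ separately, with the same argument.

\textbf{Step 1}. We restrict to the Torelli group $\mathcal T_g\subset\Gamma_g$.

By Raghunathan \cite{Ra}, $H^1(Sp(2g,\Z);V)=0$ for every finite-dimensional rational representation $V$. So $o(P)$ is determined by its restriction to $\mathcal T_g$, which is an equivariant homomorphism to $V_g$. By Johnson \cite{Jo}, his homomorphism identifies $H_1(\mathcal T_g;\C)$ with $\Lambda^3H$. Thus we must show that an equivariant linear map
$$o:\Lambda^3H=\Lambda_0^3H\oplus(\omega_g\wedge H)\longrightarrow V_g$$
is zero. By Theorem \ref{thm:munoz} and Schur's lemma, its restriction to $\Lambda_0^3H$ is multiplication by some $q\in\C[\alpha,\beta,\gamma]/J_{g-3}$.

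\textbf{Step 2}. We show that $o$ vanishes on $\omega_g\wedge H$.

Drag the disk $D$ twice around a simple closed curve $\delta$. The Johnson homomorphism takes this mapping class to $\pm2\,\omega_g\wedge\delta$. The corresponding bundle of surfaces over $S^1$ is trivial once we forget $D$. Its line bundle is dual to the graph of $2\delta$, so it agrees modulo $2$ with the constant one. The classes $\kappa_j$ do not refer to $D$. Hence $n(P)$ is pulled back from a point, where it vanishes. So $o(\omega_g\wedge\delta)=0$.

\textbf{Step 3}. We show that $q=0$.

Regard $\Sigma_g$ as $\Sigma_{g-1}$ with a small handle, whose homology has basis $x,y$. Drag the handle around a nonseparating curve $\delta\subset\Sigma_{g-1}$, staying inside $\Sigma_{g-1}\times[-1,1]\subset N_{g-1}$. This gives a loop of embeddings $N_g\subset N_{g-1}$. The Johnson homomorphism takes its monodromy to $\pm\xi$, where $\xi=\delta\wedge x\wedge y$.

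In $N_{g-1}\times S^1$, the family of surfaces is homologous to the constant family. By term (3) of Proposition \ref{prop:families}, we get $\pi(o(\xi))=0$. The primitive part of $\xi$ is
$$\xi_0=\xi-\tfrac1{g-1}\,\omega_g\wedge\delta,$$
and $o(\xi)=q\,\xi_0$ by Step 2. The map $\pi$ kills $\xi$ and takes $\omega_g$ to $\omega_{g-1}$. Therefore $q\gamma\psi_\delta=0$ in $V_{g-1}$. Theorem \ref{thm:munoz} gives $\gamma q\in J_{g-2}$, and (\ref{eq:colon}) gives $q\in J_{g-3}$.
\end{proof}

\subsection{Neighborhoods of singular fibers}

Fix a nonseparating curve $c\subset\Sigma_{g+1}\setminus D$. Attach a $2$-handle to $N_{g+1}$ along a copy of $c$ in the boundary. If the framing is the surface framing, we call the result $N^0$. It is a neighborhood of a fiber through an indefinite fold point, and
$$\partial N^0=(\Sigma_g\times S^1)\#(S^1\times S^2).$$
If the framing is one less, we call the result $N^\times$. It is a neighborhood of a Lefschetz singular fiber.

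\begin{lem}\label{lem:singular}
The inclusions of $N_{g+1}$ induce isomorphisms
$$I(N^0)\cong V_{g+1}/\ker\psi_c\quad\text{and}\quad I(N^\times)\cong V_{g+1}/\psi_cV_{g+1}.$$
\end{lem}

\begin{proof}
Let $x=\psi_c$ and $y=\psi_{c^*}$, where $c^*$ is a dual curve. We first show that ${\rm rank}(x)\ge2\dim V_g$.

Suppose $\xi\in\Lambda_0^kH_1(\Sigma_g)$. Then $(g-k+1)xy\xi$ is the sum of $\omega_{g+1}\xi$ and a primitive element of degree $k+2$. So if $xy\xi q=0$ in $V_{g+1}^\pm$ with $\xi\neq0$, then $\gamma q\in J_{g+1-k}$, and hence $q\in J_{g-k}$ by (\ref{eq:colon}). Applying this to each $Sp(2g)$-isotypic part gives ${\rm rank}(xy)\ge\dim V_g$. Now suppose that the elements $xyz_j$ are independent. Then the elements $xz_j$ and $xyz_j$ are independent together, as one sees by multiplying a relation by $y$. This proves the bound.

The exact triangle for an unknot in $\Sigma_g\times S^1$ gives $\dim I(N^0)\le2\dim V_g$. Let $f':V_{g+1}\to I(N^0)$ be induced by the inclusion, and let $f$ be induced by the reversed $2$-handle cobordism. Then $ff'$ is a nonzero multiple of $\psi_c$. By the two bounds, $f'$ is surjective and $f$ is injective. This gives the first isomorphism.

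For the second, consider the triangle
$$V_{g+1}\xrightarrow{\ j\ }I(N^\times)\longrightarrow I(N^0)\longrightarrow V_{g+1}.$$
The meridian of $c$ bounds a punctured copy of $c^*\times S^1$. So the cores of the fillings in $\partial N^\times$ and $\partial N^0$ are null-homologous, and adding them to $w$ does not change the dimensions. Placing the core in $\partial N^\times$ makes the last map equal to $f$. Hence
$$\dim I(N^\times)=\dim V_{g+1}-{\rm rank}(\psi_c).$$
Placing the core in $\partial N^0$ makes $j$ the inclusion map, and the same dimensions force $j$ to be surjective. Finally, $j$ kills $\psi_cV_{g+1}$, because $c$ is null-homologous in $N^\times$.
\end{proof}

\begin{cor}\label{cor:augmentation}
Suppose $0<r<g$ and $N$ is one of $N_g$, $N_{g+1}$, $N^0$, and $N^\times$. Then $I(N)$ is generated from $1$ by $\mu$-classes. There is a linear map $\epsilon:I(N)\to\C$ which takes $z\cdot1$ to the value of $z$ at
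$$u=2,\qquad\mu(\Sigma)=2r,\qquad\psi=0.$$
\end{cor}

\begin{proof}
Generation follows from Lemma \ref{lem:singular}. The map $\epsilon$ exists on $V_g$ and $V_{g+1}$ by Theorem \ref{thm:munoz}, and it kills $\psi_cV_{g+1}$. The same theorem shows that $\psi_c$ is nonzero on the generalized $2r$-eigenspace of $V_{g+1}$. An element of $\ker\psi_c$ therefore cannot be a unit on that eigenspace, so $\epsilon$ kills $\ker\psi_c$.
\end{proof}

\section{Broken fibrations and basic classes}\label{sec:blf}

\subsection{Basic setups}

\begin{defn}
A \textbf{fibration of genus $g$} on a closed $4$-manifold $X$ is a broken Lefschetz fibration $X\to S^2$, together with a section of square $-1$, such that the following hold.
\begin{enumerate}
\item The indefinite folds form one circle, which maps diffeomorphically to the equator.
\item The regular fibers are connected. They have genus $g+1$ in the northern hemisphere and genus $g$ in the southern one.
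\item All Lefschetz critical values lie in the northern hemisphere and differ from the pole. Their vanishing cycles are nonseparating.
\end{enumerate}
\end{defn}

We need the following form of the existence theorem for simplified broken Lefschetz pencils.

\begin{thm}[\cite{GK,Le,Wi,BaS}]\label{thm:existence}
Suppose $h\in H_2(X)$ has $h^2=n>0$. For every large enough $g$, the manifold $X\#n\cp$ has a fibration of genus $g$ with fiber class $h-\sum E_i$ and section $E_1$.
\end{thm}

Here is how this follows from the cited papers. Gay and Kirby \cite{GK} construct a broken achiral fibration with this fiber and with the exceptional spheres as sections. The homotopies of \cite{Le,Wi,BaS} can be performed away from a section. They turn the fibration into one with connected fibers and a single embedded circle of folds and cusps. A flip-and-slip move raises the genus by one. Finally, each cusp can be traded for a Lefschetz point on the higher genus side \cite{Le}. Its vanishing cycle meets that of the fold once, so it is nonseparating.

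From now on, suppose $g\ge5$. Let $\Gamma^c\subset\Gamma_{g+1}$ be the stabilizer of the unoriented curve $c$. Compression along $c$ gives a homomorphism $\Gamma^c\to\Gamma_g$.

\begin{cons}\label{cons:Z}
We build a space $Z$ with a system of pieces and a family of surfaces.
\begin{enumerate}
\item Start with $B\Gamma_{g+1}\sqcup B\Gamma_g$, with the universal bundles of pieces $N_{g+1}$ and $N_g$ and their central surfaces.
\item Attach $B\Gamma^c\times[-1,1]$ along the two homomorphisms, and call the result $Z^\circ$. Let $W$ be the compression body of $c$, with a Morse function $W\to[-2,2]$ that has one critical point, at level $0$. The piece over $B\Gamma^c\times[-1,1]$ is $W\times[-1,1]=N^0$. The surface over $(b,s)$ is the level set at $s$ in $W\times\{0\}$. At $s=\pm1$, product neighborhoods of the level sets give the embeddings of the smaller pieces.
\item Attach a $2$-cell to $B\Gamma_{g+1}$ along the Dehn twist about $c$. The piece over it is $N^\times$, viewed as a Lefschetz fibration over a slightly larger disk, and the surfaces are the fibers. Over the boundary of the cell, the smaller pieces are preimages of small disks, framed by translation.
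\item Attach one \textbf{polar cell} to each of $B\Gamma_{g+1}$ and $B\Gamma_g$. The piece is the product of the surface with a slightly larger disk, and the surfaces are again the fibers. Over the boundary, the small disks are framed by polar coordinates. The northern cell is attached along a constant loop. For the southern cell we rotate $D$ once along the boundary, in the direction appropriate to a section of square $-1$. So it is attached along a twist about $\partial D$.
\end{enumerate}
In every piece, $w$ is dual to the section through $p$.
\end{cons}

Suppose $X\to S^2$ is a fibration of genus $g$. Frame the base by polar coordinates away from the poles, and trivialize a neighborhood of the section away from the south pole. A connection identifies the preimage of a small disk around each regular value with $N_{g+1}$ or $N_g$. Near the equator, the preimage of a small rectangle is $N^0$, and the preimage of the annulus is a bundle of compression bodies over $S^1$. Near each Lefschetz value the fibration is isomorphic to the one in (3), and near each pole it is the one in (4).

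We thus obtain a classifying map $S^2\to Z$. The pulled back system is embedded in $X\times S^2$, the surfaces are the fibers, and $w$ is dual to the section. Let $[X]_Z\in H_2(Z;\Q)$ be the class of this map.

\begin{lem}\label{lem:homology}
The classes $[X]_Z$ of all fibrations of genus $g$ lie in an affine subspace of dimension at most two. Both $\chi(X)$ and $\sigma(X)$ are given by affine functions on this subspace.
\end{lem}

\begin{proof}
We use rational coefficients. Mapping class groups of surfaces of genus at least three have $H_1=0$. The group $\Gamma^c$ has a subgroup of index two that is a quotient of such a group, so $H_1(\Gamma^c)=0$. By Harer \cite{Ha}, the groups $H_2(\Gamma_g)$ and $H_2(\Gamma_{g+1})$ are one-dimensional. The map $\Gamma^c\to\Gamma_g$ has a section, given by diffeomorphisms that fix a small handle next to $D$. So it is surjective on $H_2$.

The Mayer--Vietoris sequence now gives $\dim H_2(Z^\circ)\le1$. Since $H_1(Z^\circ)=0$, each of the three $2$-cells adds one to the dimension. The class $[X]_Z$ has coefficient one on both polar cells, which proves the first claim. Its coefficient on the remaining cell is the number $m$ of Lefschetz points, and $\chi(X)=2-4g+m$.

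For the signature, note that the surfaces in Construction \ref{cons:Z} form a singular fibration over $Z$. Pull it back along a map from an oriented manifold that is transverse to $B\Gamma^c\times\{0\}$ and to the centers of the $2$-cells. The total space is a smooth oriented manifold. Thus the signature of the total space defines a homomorphism on the bordism group $\Omega_2(Z)=H_2(Z;\Z)$.
\end{proof}

\subsection{Sweeping the relation}

Fix $0<r<g$. Consider finitely many manifolds $X$ that satisfy the hypotheses of Theorem \ref{thm:main}, each with a fibration of genus $g$. Let $\Sigma$ be the fiber class, let $w$ be dual to the section, and put
$$\lambda(X)=\sum_{K\cdot\Sigma=2r}\lambda_K^w.$$

Choose an integer $M>\dim V_{g+1}+5$ that exceeds every $|K\cdot\Sigma|$ for these manifolds. Choose a polynomial $\eta$ such that $\eta-1$ vanishes to order $M$ at $2r$, and $\eta$ vanishes to order $M$ at all other points $2j$ and $2ij$ with $j\in\Z$ and $|j|\le M$. Replace $a$ by its Taylor polynomial of degree $M$ at $u=2$. Define
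$$P=\eta(\kappa_1)\,\big(a(\U)/[S_b]-r\big).$$
This is a polynomial in the classes $\kappa_j$. By Theorem \ref{thm:period}, it vanishes in $V_{g+1}$ and in $V_g$. Hence it also vanishes in $I(N^0)$ and $I(N^\times)$.

We give each of the two polar pieces the fixed insertion $\eta(\mu(\Sigma))$, placed on its central fiber. Let $\Theta(X)$ be the Donaldson invariant of $X$ with these two fixed insertions, together with the insertion swept out by $P$ over $S^2$. We compute $\Theta(X)$ in two ways.

\begin{lem}\label{lem:local}
There is a class $\nu\in H^2(Z;\C)$, independent of $X$, such that
$$\Theta(X)=\tfrac12\lambda(X)\,\langle\nu,[X]_Z\rangle.$$
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:families} to the $3$-skeleton of $Z$. We may assume that the classifying maps are inclusions of subcomplexes.

\textbf{Step 1}. We show that the first obstruction $o(P)\in H^1(Z;\mathcal H^{\rm odd})$ vanishes.

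Attaching $2$-cells cannot enlarge $H^1$, so we may restrict to $Z^\circ$. There is an exact sequence
$$H^0(\Gamma^c;I(N^0)^{\rm odd})\to H^1(Z^\circ;\mathcal H^{\rm odd})\to H^1(\Gamma_{g+1};V_{g+1}^{\rm odd})\oplus H^1(\Gamma_g;V_g^{\rm odd}).$$
The image of $o(P)$ on the right is zero by Theorem \ref{thm:first}. The group $\Gamma^c$ contains an element that acts as $-1$ on $H_1(\Sigma_{g+1})$. By Lemma \ref{lem:singular}, this element acts as $-1$ on $I(N^0)^{\rm odd}$. So the group on the left is zero.

\textbf{Step 2}. We define $\nu$.

By Step 1, we can represent $n(P)$ by a cocycle supported on simplices of dimension at least two. Its leading term is a $2$-cocycle $n_2$ with coefficients in $\mathcal H$. The maps $\epsilon$ of Corollary \ref{cor:augmentation} commute with all maps in this coefficient system. For the maps into the polar pieces, this uses $\eta(2r)=1$. Let $\nu=[\epsilon\circ n_2]$.

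\textbf{Step 3}. We check that term (4) of Proposition \ref{prop:families} applies to $X$.

Take the constant metric on $X$ to have two long necks $[-L,L]\times\Sigma\times S^1$, one around each polar fiber. Over any simplex of a fine triangulation of $S^2$, the pieces avoid at least one of these necks. We change the metric and the perturbation only near the pieces. So every metric in the family contains one of the two long necks unchanged.

For such a metric, the class $\Sigma$ is represented by a closed $2$-form of $L^2$ norm $O(L^{-1/2})$. The curvature of a reducible solution has odd pairing with $\Sigma$, since $w\cdot\Sigma=1$. Its energy is therefore at least a constant times $L$. Only finitely many instanton numbers occur, so there are no reducible solutions when $L$ is large.

\textbf{Step 4}. We evaluate.

By Proposition \ref{prop:families}, $\Theta(X)$ is obtained by applying the maps $I(N)\to\C$ of the complements to $n_2$, and evaluating on $[S^2]$. The complement of each piece contains at least one of the two fixed insertions. So its map takes $z\cdot1$ to $D_X^w(\eta(\mu(\Sigma))^jz)$, where $j=1$ or $2$.

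Since $b_1(X)=0$, this number vanishes whenever $z$ contains a $\psi$-class. Since $\Sigma^2=0$, formula (\ref{eq:structure}) shows that it equals $\frac12\lambda(X)\epsilon(z\cdot1)$ in general. By Corollary \ref{cor:augmentation}, the elements $z\cdot1$ span $I(N)$. Hence the map is $\frac12\lambda(X)\epsilon$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:global}
We have
$$\Theta(X)=-\frac1{128}\sum_{K\cdot\Sigma=2r}\lambda_K^w\,\big(K^2-5\chi(X)-6\sigma(X)\big).$$
\end{lem}

\begin{proof}
For a product of $l$ classes $\kappa_j$, the swept cycle consists of the $l$-tuples of points that lie in a common fiber. It is the preimage of the small diagonal of $(S^2)^l$. So it is homologous to the sum of the $l$ cycles $\Sigma\times\dots\times X\times\dots\times\Sigma$. In other words, sweeping is the derivation that takes $\U^j/[\Sigma]$ to $\U^j/[X]$. Writing $\eta$ for $\eta(\mu(\Sigma))$, we get
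\begin{equation}\label{eq:swept}
\Theta(X)=D_X^w\big(\eta^3\cdot a(\U)/[X]\big)+D_X^w\big(\mathbf k\,\eta^2\eta'\,(a(\U)/[\Sigma]-r)\big).
\end{equation}

Let $h_i$ be a basis of $H_2(X;\Q)$, and let $Q^{ij}$ be the inverse of the intersection matrix. Since $b_1(X)=0$, the K\"unneth formula gives
$$a(\U)/[X]=a'(u)\,\mathbf k+\tfrac12a''(u)\sum_{i,j}Q^{ij}\mu(h_i)\mu(h_j).$$
The moduli space has dimension $8\mathbf k-3(1+b_2^+)$. So on polynomials in $u$ and $\mu=\mu(\Sigma)$, multiplication by $\mathbf k$ can be replaced by the operator
$$\tfrac38(1+b_2^+)+\tfrac12u\,\partial_u+\tfrac14\mu\,\partial_\mu.$$

All derivatives of $\eta$ of order at most two vanish at the points $K\cdot\Sigma$ and $iK\cdot\Sigma$. By (\ref{eq:structure}), the second term of (\ref{eq:swept}) is therefore zero. For the same reason, the term involving $\mathbf k$ in $a(\U)/[X]$ contributes
$$\tfrac12\lambda(X)\big(\tfrac38(1+b_2^+)\,a'(2)+a''(2)\big).$$

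For the remaining term, apply $\sum Q^{ij}\partial_i\partial_j$ to $e^{h^2/2+K\cdot h}$ at $h=t\Sigma$. The result is
$$\big(b_2+K^2+2t\,K\cdot\Sigma\big)\,e^{tK\cdot\Sigma}.$$
Now apply $\eta^3(\partial_t)$ at $t=0$. This kills the term linear in $t$, selects the classes with $K\cdot\Sigma=2r$, and removes the second sum in (\ref{eq:structure}). So the remaining term contributes
$$\tfrac14a''(2)\sum_{K\cdot\Sigma=2r}\lambda_K^w(b_2+K^2).$$

Finally, substitute $a'(2)=\frac12$, $a''(2)=-\frac1{32}$, $b_2+2=\chi$, and $1+b_2^+=\frac12(\chi+\sigma)$.
\end{proof}

\subsection{Determining the constants}

\begin{proof}[Proof of Proposition \ref{prop:fibered}]
Fix $r>0$. We compare $\widetilde X$ with three examples. Each is obtained by blowing up once more a manifold that has a class $h'$ of square $1$. Let $T$ and $S$ be the fiber and a section of $E(m)$, and let $E'$ be an exceptional class.
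\begin{enumerate}
\item In $E(2)\#\cp$, take $h'=S+jT-(2r-1)E'$, where $2j-2=(2r-1)^2+1$.
\item In $E(2)\#2\cp$, take the same class.
\item In $E(3)\#\cp$, take $h'=S+jT-(2r-2)E'$, where $2j-3=(2r-2)^2+1$.
\end{enumerate}
Call the blown up manifolds $X_1$, $X_2$, and $X_3$. They have
$$(\chi,\sigma)=(26,-18),\quad(27,-19),\quad(38,-26),$$
and these three points are affinely independent.

By Subsection \ref{sub:series}, all basic classes of the $X_i$ satisfy $K^2=2\chi+3\sigma$. Moreover, the function $\sum\lambda_K^we^{tK\cdot\Sigma}$ is
$$\pm\sinh t\,\cosh((2r-1)t)\ \text{ for }X_1,X_2,\qquad\pm\sinh^2t\,\cosh((2r-2)t)\ \text{ for }X_3.$$
In each case the top exponent is $2r$, so $\lambda(X_i)\ne0$.

By Theorem \ref{thm:existence}, there is a $g>\max(r,4)$ such that $\widetilde X$, $X_1$, $X_2$, and $X_3$ all have fibrations of genus $g$ with the stated fiber classes and sections. We apply the previous subsection to these four manifolds.

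By Lemma \ref{lem:homology} and the affine independence above, $\chi$ and $\sigma$ are coordinates on the affine subspace that contains the four classes in $H_2(Z;\Q)$. So $\nu$ restricts to an affine function $\ell(\chi,\sigma)$ there. Lemmas \ref{lem:local} and \ref{lem:global} give
$$\sum_{K\cdot\Sigma=2r}\lambda_K^w\,\big(K^2-5\chi-6\sigma+64\,\ell(\chi,\sigma)\big)=0$$
for each of the four manifolds. For the $X_i$, this says that $64\,\ell(\chi,\sigma)=3\chi+3\sigma$. The equality holds at three affinely independent points, so it holds identically. Substituting it into the equation for $\widetilde X$ proves the proposition.
\end{proof}

\section{Remarks and further directions}\label{sec:future}

First, the simple type hypothesis entered only through (\ref{eq:structure}). Without it, the map $\epsilon$ would have to take values in $\C[[u-2]]$, and the polar cells would contribute derivatives in $u$. We have not computed these terms. The formula of Moore and Witten \cite{MW} suggests the following answer.

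\begin{conj}
Suppose $X$ is closed, with $b_1=0$ and $b_2^+>1$. Suppose $K$ is a Donaldson basic class, and $n$ is the largest power of $u-2$ that does not annihilate its contribution. Then $K^2=2\chi+3\sigma+8n$.
\end{conj}

Second, Theorems \ref{thm:period} and \ref{thm:first} do not involve a closed manifold. If one sweeps a cobordism instead, its two ends should contribute operators on Floer homology, in place of the scalars that came from the polar cells. We expect the eigenvalues of these operators to give the missing Maslov grading.

\begin{conj}
The framed instanton homology of a rational homology sphere has a $\Q$-grading with the following property. For a cobordism $W$ with $b_1(W)=0$ between such manifolds, the summand of $I^\sharp(W)$ associated in \cite{BS1} to a class $s$ is homogeneous of degree $\frac14(s^2-2\chi(W)-3\sigma(W))$.
\end{conj}

This would complement the last conjecture of \cite{LY}, which concerns the domains of these summands for surgery cobordisms.

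\end{document}
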